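\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\qs}{q^{\mathrm{sm}}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}

\title[Castelnuovo's criterion over imperfect fields]{Castelnuovo's criterion and the L\"uroth problem for surfaces over imperfect fields}
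\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Castelnuovo's rationality criterion to imperfect fields: a regular, projective, geometrically integral surface becomes rational over a separable extension of the ground field exactly when its bigenus vanishes and its smooth locus carries no non-zero $1$-form.
As an application, we solve the separable L\"uroth problem and Zariski's birational cancellation problem for surfaces over every separably closed field: separably unirational surfaces, and in particular stably rational ones, are rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to determine which surfaces over an arbitrary field $k$ become rational over a separable extension of $k$. These are the surfaces whose birational geometry can be deduced from that of the plane by Galois descent. The case of interest is that of an imperfect field, for instance the function field of the base of a threefold fibration in characteristic $p>0$.

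Over an algebraically closed field, Castelnuovo's criterion says that a smooth projective surface $X$ is rational if and only if $h^1(X,\OO_X)$ and $P_2(X)=h^0(X,2K_X)$ both vanish. In positive characteristic it is due to Zariski \cite{Zar58}. It has two classical consequences:
\begin{enumerate}
\item[(L)] every separably unirational surface is rational (the L\"uroth problem);
\item[(Z)] every stably rational surface is rational (Zariski's cancellation problem).
\end{enumerate}
Over a non-closed field the Galois group can obstruct both. Minimal cubic surfaces with a rational point violate (L) \cite{Man66,Kol02}, and the surfaces of \cite{BCSS85} violate (Z). The natural setting for Castelnuovo's theorem is therefore a \emph{separably closed} field. Over such a field, Coombes \cite{Coo88} proved that a \emph{smooth} projective geometrically rational surface is rational. However, if $k$ is imperfect, a surface has a regular projective model but need not have a smooth one.

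Much has been learnt recently about regular surfaces. Bernasconi, Fanelli, Schneider and Zimmermann \cite{BFSZ24} establish the Sarkisov program for them and deduce that a rational Mori fibre space satisfies $K_X^2\geq5$. Bernasconi and Tanaka \cite{BT24} prove rationality results in the opposite direction. Fanelli and Schr\"oer \cite{FS25} describe the minimal regular surfaces with $h^1(X,\OO_X)=P_2(X)=0$. The irrationality criteria obtained in this way rest on the factorisation of birational maps, so they give no information on dominant maps from $\PP^n_k$ or on the products $X\times\PP^n_k$. To our knowledge, (L) and (Z) have remained open over separably closed imperfect fields.

\subsection*{The rationality criterion}
All our varieties are geometrically integral. For a variety $X$ with smooth locus $X^{\sm}$, put
\[
\qs(X)=\dim_k H^0(X^{\sm},\Omega^1_{X/k})\in\mathbb{N}\cup\{\infty\}.
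\]
No condition is imposed at the non-smooth points. For a smooth complex projective surface, this number is the irregularity. Our main result says that Castelnuovo's criterion holds over every field once the irregularity is understood in this sense.

\begin{theoremA}[cf.\ Theorem~\ref{thm:castelnuovo}]
Let $X$ be a regular projective surface over an arbitrary field $k$. Then $X$ becomes rational over a finite separable extension of $k$ if and only if
\[
\qs(X)=P_2(X)=0.
\]
\end{theoremA}

Both numbers can be computed over an algebraic closure $\kb$. Hence, if $k$ is separably closed, the rationality of $X$ over $k$ depends only on the singular surface $X_{\kb}$, and not on which regular $k$-form of it is chosen. We also determine when $\qs(X)$ can be replaced by the usual invariant.

\begin{theoremB}[cf.\ Theorem~\ref{thm:numerical}]
Let $k$ be a separably closed imperfect field of characteristic $p$. The conditions $h^1(X,\OO_X)=P_2(X)=0$ characterise the rational surfaces among the regular projective $k$-surfaces if and only if $p\geq7$.
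\end{theoremB}

The proof of Theorem A starts from an elementary observation: a morphism from a smooth scheme to a regular scheme never meets the non-smooth locus. It follows that $\qs$ is a birational invariant, and that it vanishes on separably unirational varieties. The main task is then to construct a $1$-form on the smooth locus of \emph{every} irrational Mori fibre space over a separably closed field. For del Pezzo surfaces, Riemann--Roch produces such a form as soon as the total Tjurina number exceeds the number of exceptional curves by at least two. The remaining cases are settled by logarithmic forms and a lattice computation. Conic bundles need attention only in characteristic $2$, where we write the forms down.

The use of differential forms on singular varieties in characteristic $p$ as an obstruction to rationality goes back to Koll\'ar \cite{Kol95}. He also studied the effect of non-smooth points on birational maps of regular surfaces \cite[\S5]{Kol96a}. An essential input for us is the classification, by Hirokado \cite{Hir04} and Schr\"oer \cite{Sch08}, of the rational double points that have a regular twisted form. We do not use the classification of Sarkisov links.

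\subsection*{Applications}
The first application settles (L) and (Z).

\begin{theoremC}[cf.\ Theorem~\ref{thm:luroth}]
For a surface over a separably closed field, rationality, stable rationality, retract rationality and separable unirationality are equivalent.

In terms of fields: let $k$ be separably closed, and let $k\subset L\subset k(x_1,\dots,x_n)$ be a subfield of transcendence degree $2$ over which $k(x_1,\dots,x_n)$ is separable. Then $L$ is purely transcendental over $k$.
\end{theoremC}

It follows that, over such a field, every $2$-dimensional quotient of $\PP^n_k$ by a subgroup of the Cremona group is rational (Corollary~\ref{cor:cremona}). We also obtain a criterion for a threefold fibration to become birationally trivial after a separable base change (Corollary~\ref{cor:fibrations}).

Theorem C leaves room for inseparable parametrisations, and we do not classify the surfaces that admit one. We do show that they need not exist, even for del Pezzo surfaces that acquire only rational double points over $\kb$. Regular cubic surfaces that are not unirational were constructed earlier in \cite[Example~17]{Kol02} and \cite{OS20}.

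\begin{theoremD}[cf.\ Theorem~\ref{thm:nonunirational}]
Over a suitable separably closed field of characteristic $2$, there is a regular, geometrically normal del Pezzo surface of degree $2$ which has a dense set of rational points and is not unirational.
\end{theoremD}

Section~\ref{sec:prelim} collects the known results that we use. In Section~\ref{sec:forms} we study the invariant $\qs$, and in Section~\ref{sec:mfs} we construct $1$-forms on Mori fibre spaces. Theorems A and B are proved in Section~\ref{sec:criterion}, and the applications in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{enumerate}
\item Unless stated otherwise, $k$ is a field of characteristic $p>0$, with algebraic closure $\kb$. For a $k$-scheme $X$ we write $\Xb=X\times_k\kb$.
\item A \emph{variety} is a separated, geometrically integral $k$-scheme of finite type. Its smooth locus $X^{\sm}$ is open and dense. A \emph{surface} is a variety of dimension $2$.
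\item For a regular projective surface $X$, we denote by $\omega_X=\OO_X(K_X)$ its dualising sheaf, and put $P_2(X)=h^0(X,\omega_X^{\otimes2})$. The scheme $\Xb$ is a local complete intersection, so it is normal if and only if $X\setminus X^{\sm}$ is finite.
\item By flat base change, the numbers $\qs(X)$, $P_2(X)$ and $h^i(X,\OO_X)$ do not change under extensions of $k$.
\item A dominant rational map $Y\dashrightarrow X$ is \emph{separable} if $k(Y)/k(X)$ is a separable extension. We call $X$ \emph{separably unirational} if there is such a map with $Y=\PP^n_k$ for some $n$. We call $X$ \emph{retract rational} if the identity of a dense open subset of $X$ factors through an open subset of some $\PP^n_k$.
\item A \emph{del Pezzo surface} is a regular projective surface with $-K_X$ ample. A \emph{Mori conic bundle} is a morphism $\pi\colon X\to B$ from a regular projective surface to a regular projective curve such that $\pi_*\OO_X=\OO_B$, $\rho(X/B)=1$ and $-K_X$ is $\pi$-ample.
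\end{enumerate}

\subsection{Birational geometry of regular surfaces}
Every surface has a regular projective model \cite{Lip78}. Blowing up a closed point of such a model changes neither $P_2$ nor $h^1(\OO)$.

\begin{theorem}[{\cite[Theorem~1.1]{Tan18}}]\label{thm:mmp}
Every regular projective surface is obtained by successive blow-ups of closed points from a regular projective surface $X$ of one of three types: $K_X$ is nef, $X$ is a del Pezzo surface of Picard rank $1$, or $X$ is a Mori conic bundle.
\end{theorem}

\begin{theorem}[{\cite[Proposition~2.18, Theorems~3.3 and~3.7]{BT22}}]\label{thm:BT}
\leavevmode
\begin{enumerate}
\item Every fibre of a Mori conic bundle is an integral plane conic over the residue field of the base point.
\item If $X$ is a del Pezzo surface and $\Xb$ is normal, then $\Xb$ has at worst rational double points.
\item If $X$ is a del Pezzo surface and $p\geq5$, then $\Xb$ is normal.
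\end{enumerate}
\end{theorem}

In case (2), the minimal resolution of $\Xb$ is a weak del Pezzo surface. In particular, $\Xb$ is rational and $H^1(X,\OO_X)=0$.

\begin{lemma}\label{lem:sepclosed}
Let $X$ be a projective variety over a separably closed field $k$.
\begin{enumerate}
\item The set $X^{\sm}(k)$ is dense in $X$. If $X$ is a quadric hypersurface, then $X$ is rational.
\item If $H^1(X,\OO_X)=0$, then $\Pic(X)=\Pic(\Xb)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density in (1) is standard. For a quadric, project from a point of $X^{\sm}(k)$. In (2), the Picard scheme of $X$ has zero tangent space, so it is \'etale and all its $\kb$-points are defined over $k$. These come from line bundles on $X$ because $X(k)\neq\emptyset$.
\end{proof}

To check that our examples are regular we use the following form of the Jacobian criterion \cite[Tag~07PF]{Stacks}: if $A$ is a regular ring, $f\in A$, and some derivation of $A$ sends $f$ to a unit, then $A/(f)$ is regular.

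\subsection{Rational double points}
Let $x$ be a rational double point over $\kb$, with local equation $f(u,v,w)=0$. We denote by $\mu_x$ the number of exceptional curves on its minimal resolution, and by
\[
\tau_x=\dim_{\kb}\kb[[u,v,w]]/(f,f_u,f_v,f_w)
\]
its Tjurina number. The names of the singularities and the values of $\tau_x$ below are taken from Artin's tables \cite{Art77}.

\begin{theorem}[{\cite{Hir04}, \cite[Theorem~6.1]{Sch08}}]\label{thm:rdp}
Let $X$ be a regular surface and let $x\in\Xb$ be a rational double point. Then the type of $x$ is among the following.
\[
\begin{array}{c|l|l}
p&\text{type}&\tau_x\\ \hline
\text{any}&A_{p^e-1}\ (e\geq1)&p^e\\
5&E_8^0&10\\
3&E_6^0,\ E_8^0&9,\ 12\\
2&D_{2n}^0,\ D_{2n+1}^0\ (n\geq2)&4n,\ 4n\\
2&E_6^0,\ E_7^0,\ E_8^0&8,\ 14,\ 16
\end{array}
\]
In particular, $\tau_x=\mu_x+1$ if $x$ has type $A$, and $\tau_x\geq\mu_x+2$ otherwise.
\end{theorem}

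\section{Differential forms on the smooth locus}\label{sec:forms}

\subsection{Birational invariance}
A rational point of a regular $k$-scheme is a smooth point. We need the following extension of this familiar fact, for which we claim no originality.

\begin{lemma}\label{lem:smoothlocus}
Let $f\colon S\to X$ be a morphism of separated $k$-schemes of finite type, with $S$ smooth and $X$ regular. Then $f(S)\subset X^{\sm}$.
\end{lemma}

\begin{proof}
The scheme $S\times_kX$ is smooth over $X$, hence regular. The graph $\Gamma\simeq S$ of $f$ is a regular closed subscheme of it, so $\Gamma$ is locally defined by a regular sequence. By flatness, the same holds for $\overline\Gamma\subset\overline S\times_{\kb}\Xb$. Since $S$ is smooth, $\overline\Gamma$ is regular. A Noetherian local ring is regular if its quotient by a regular sequence is regular. Therefore $\overline S\times_{\kb}\Xb$ is regular along $\overline\Gamma$. The projection to $\Xb$ is flat, so $\Xb$ is regular at every point of the image of $\overline\Gamma$.
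\end{proof}

\begin{proposition}\label{prop:pullback}
Let $f\colon Y\dashrightarrow X$ be a separable dominant map of varieties, with $X$ regular and proper. For every $m\geq1$, pull-back gives an injection
\[
H^0\bigl(X^{\sm},(\Omega^1_{X/k})^{\otimes m}\bigr)\hookrightarrow H^0\bigl(Y^{\sm},(\Omega^1_{Y/k})^{\otimes m}\bigr).
\]
In particular, $\qs$ is a birational invariant of regular proper varieties.
\end{proposition}

\begin{proof}
As $X$ is proper, $f$ is defined on an open subset $V\subset Y^{\sm}$ whose complement in $Y^{\sm}$ has codimension at least $2$. By Lemma~\ref{lem:smoothlocus}, $f(V)\subset X^{\sm}$. So a tensor on $X^{\sm}$ pulls back to $V$, and it extends to $Y^{\sm}$ because it is a section of a vector bundle on a normal scheme. The pull-back is injective because separability makes $\Omega^1_{k(X)/k}\otimes_{k(X)} k(Y)\to\Omega^1_{k(Y)/k}$ injective.
\end{proof}

\begin{corollary}\label{cor:vanishing}
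If a regular projective surface $X$ is separably unirational, then $\qs(X)=P_2(X)=0$.
\end{corollary}

\begin{proof}
The sheaf $\Omega^1_{\PP^n}$ embeds in $\OO(-1)^{\oplus(n+1)}$, so its positive tensor powers have no sections. On $X^{\sm}$, the sheaf $\omega_X=\Omega^2_{X/k}$ embeds in $(\Omega^1_{X/k})^{\otimes2}$ by $a\wedge b\mapsto a\otimes b-b\otimes a$. Apply Proposition~\ref{prop:pullback} with $m=1$ and $m=4$.
\end{proof}

\subsection{Consequences of the vanishing of $\qs$}

\begin{lemma}\label{lem:functions}
Let $X$ be a variety with $\qs(X)=0$. Then:
\begin{enumerate}
\item $H^0(X^{\sm},\OO_X)=k$;
\item $\Pic(\Xb^{\sm})$ has no $p$-torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k=\kb$ and $X=X^{\sm}$. A rational function on $X$ then has zero differential if and only if it is a $p$-th power.

(1) A non-constant regular function can be written as $h^{p^e}$, where $h\in k(X)$ is not a $p$-th power. By normality $h$ is regular, so $dh$ is a non-zero regular $1$-form.

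(2) Suppose that $pD=\operatorname{div}(g)$. Locally, $g$ is a unit times a $p$-th power, so the form $dg/g$ is regular. It is therefore zero. Hence $g=h^p$ and $D=\operatorname{div}(h)$.
\end{proof}

\begin{proposition}\label{prop:irregularity}
Let $X$ be a regular projective surface over a separably closed field. If $\qs(X)=0$ and $H^2(X,\OO_X)=0$, then $H^1(X,\OO_X)=0$.
\end{proposition}

\begin{proof}
We first show that the absolute Frobenius $F$ is injective on $H^1(X,\OO_X)$. Let $\xi$ be a class with $F\xi=0$, represented by a cocycle $(g_{ij})$ on an affine open cover $(U_i)$. Write $g_{ij}^p=h_i-h_j$ with $h_i\in\OO(U_i)$, and put $V_i=U_i\cap X^{\sm}$.

The forms $dh_i$ glue to a $1$-form on $X^{\sm}$, so they vanish on $V_i$. Hence $h_i=a_i^p$ for some $a_i\in\OO(V_i)\otimes_k\kb$. Since $\Xb$ is reduced, $g_{ij}=a_i-a_j$. Applying a $k$-linear retraction $\kb\to k$ to the $a_i$, we obtain $b_i\in\OO(V_i)$ with $g_{ij}=b_i-b_j$. The functions $b_i^p-h_i$ now glue to a function on $X^{\sm}$, which is constant by Lemma~\ref{lem:functions}. Thus $b_i^p\in\OO(U_i)$. As $U_i$ is normal, $b_i\in\OO(U_i)$, and so $\xi=0$.

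Suppose that $H^1(X,\OO_X)\neq0$. By the above, $F$ is not nilpotent on $H^1(\Xb,\OO_{\Xb})$. A $p$-linear endomorphism $F$ of a finite-dimensional $\kb$-vector space has $F-1$ surjective, and it has a non-zero fixed vector unless it is nilpotent. Since $H^2(\Xb,\OO_{\Xb})=0$, the Artin--Schreier sequence gives
\[
H^1_{\text{\'et}}(\Xb,\ZZ/p)\neq0\qquad\text{and}\qquad H^2_{\text{\'et}}(\Xb,\ZZ/p)=0.
\]
A non-trivial $\ZZ/p$-torsor on $\Xb$ therefore lifts successively to a $\ZZ/p^n$-torsor for every $n$. So $\pi_1(\Xb)$ surjects onto $\ZZ_p$.

Let $Y\to\Xb$ be a projective resolution of singularities. Since $\kb/k$ is purely inseparable, every connected finite \'etale cover of $\Xb$ is the base change of a connected finite \'etale cover of $X$, and is homeomorphic to it. The latter is regular, hence irreducible. The cover of $\Xb$ is thus irreducible, and its pull-back to $Y$ is connected. This shows that $\pi_1(Y)\to\pi_1(\Xb)$ is surjective, so $\pi_1(Y)^{\mathrm{ab}}$ is infinite.

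The group $\pi_1(Y)^{\mathrm{ab}}$ is an extension of the Tate module of $\operatorname{Alb}(Y)$ by a finite group \cite{KL81}. Hence $\operatorname{Alb}(Y)\neq0$. Igusa's inequality $h^0(Y,\Omega^1_Y)\geq\dim\operatorname{Alb}(Y)$ \cite{Igu55} gives a non-zero $1$-form on $Y$. By Proposition~\ref{prop:pullback}, applied to $\Xb\dashrightarrow Y$, it yields a non-zero $1$-form on $\Xb^{\sm}$. This contradicts $\qs(X)=0$.
\end{proof}

\subsection{A lower bound}
The next inequality is our main source of $1$-forms.

\begin{proposition}\label{prop:RR}
Let $Z$ be a normal projective surface over $\kb$ with at worst rational double points, and let $\tau=\sum_x\tau_x$. Then
\[
2\qs(Z)\geq K_Z^2-10\chi(\OO_Z)+\tau.
\]
\end{proposition}

\begin{proof}
Embed $Z$ in a projective space $\PP$. As $Z$ is a local complete intersection, its normal sheaf $N$ is locally free. We have an exact sequence
\[
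0\to T_Z\to T_{\PP}|_Z\to N\to\mathcal{E}xt^1(\Omega^1_Z,\OO_Z)\to0,
\]
whose last term has length $\tau$. The virtual tangent bundle $\mathcal T=[T_\PP|_Z]-[N]$ has rank $2$ and first Chern class $-K_Z$. Let $c_2$ be the degree of its second Chern class. Riemann--Roch for local complete intersections \cite[Corollary~18.3.1]{Ful98} gives
\[
12\chi(\OO_Z)=K_Z^2+c_2,\qquad \chi(\mathcal T\otimes\omega_Z)=2\chi(\OO_Z)-c_2 .
\]
Therefore
\[
\chi(T_Z\otimes\omega_Z)=K_Z^2-10\chi(\OO_Z)+\tau .
\]
The sheaf $T_Z\otimes\omega_Z$ is torsion-free and restricts to $\Omega^1_Z$ on $Z^{\sm}$, so $h^0(T_Z\otimes\omega_Z)\leq\qs(Z)$. By Serre duality, $H^2(Z,T_Z\otimes\omega_Z)$ is dual to $\Hom(T_Z,\OO_Z)$, which also injects into $H^0(Z^{\sm},\Omega^1_Z)$. Hence $\chi(T_Z\otimes\omega_Z)\leq2\qs(Z)$.
\end{proof}

\section{Mori fibre spaces over separably closed fields}\label{sec:mfs}

Throughout this section, $k$ is separably closed of characteristic $p>0$.

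\subsection{del Pezzo surfaces}
Let $X$ be a del Pezzo surface of Picard rank $1$ such that $\Xb$ is normal. Let $Y\to\Xb$ be the minimal resolution, and let $R\subset\Pic(Y)$ be the root lattice spanned by the exceptional curves. Its rank is $\mu=\sum_x\mu_x$. The lattice $\Pic(Y)$ is unimodular of rank $10-K_X^2$. By Lemma~\ref{lem:sepclosed} we have $\rho(\Xb)=1$, and rational double points are $\mathbb{Q}$-factorial. Hence
\begin{equation}\label{eq:rank}
10-K_X^2=\mu+1,\qquad \Pic(\Xb^{\sm})=\Pic(Y)/R .
\end{equation}

\begin{lemma}\label{lem:typeA}
In this situation, suppose that $R$ is primitive in $\Pic(Y)$ and has type $A_{n-1}$, where $n=1$ means $R=0$. Then $n\in\{1,2,5\}$ and $X$ is rational. If $n=1$, then $X\simeq\PP^2_k$.
\end{lemma}

\begin{proof}
The lattice $R^\perp$ has rank $1$ and contains $K_Y$. Write $R^\perp=\ZZ H$ and $-K_Y=mH$ with $m\geq1$. Since $R$ is primitive in a unimodular lattice, $H^2=|\det R|=n$. By \eqref{eq:rank}, $m^2n=K_X^2=10-n$, that is,
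\[
n(m^2+1)=10 .
\]
So $n\in\{1,2,5\}$, and $K_X^2$ is $9$, $8$ or $5$ respectively. Rationality in these degrees is a special case of \cite{BT24}; we give the short argument.

If $n=1$, then $\Xb\simeq\PP^2_{\kb}$. If $n=2$, then $Y$ is the Hirzebruch surface $\mathbb{F}_2$ and $\Xb$ is a quadric cone. By Lemma~\ref{lem:sepclosed}, the hyperplane bundle descends to $X$ in both cases. So $X$ is $\PP^2_k$ or a quadric, and it is rational.

If $n=5$, then $|-K_X|$ embeds $X$ in $\PP^5_k$ as an intersection of quadrics \cite[Theorem~4.4]{HW81}. The surface $\Xb$ contains finitely many lines, namely the images of the $(-1)$-curves of $Y$. Choose $x\in X^{\sm}(k)$ on none of them. Let $\Pi$ be the embedded tangent plane at $x$, and let $\sigma\colon X'\to X$ be the blow-up of $x$, with exceptional curve $E$. The hyperplanes containing $\Pi$ define a net in $|-\sigma^*K_X-2E|$.

A geometric base point of this net is either a point of $\Pi\cap\Xb$ different from $x$, or a tangent direction at $x$ on which the second fundamental form vanishes. In both cases we get a line through $x$ that meets $\Xb$ in a scheme of length at least $3$. Such a line lies on every quadric containing $\Xb$, hence on $\Xb$, contrary to the choice of $x$. The net therefore defines a morphism $X'\to\PP^2_k$, of degree $(-\sigma^*K_X-2E)^2=5-4=1$.
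\end{proof}

\begin{proposition}\label{prop:dP}
A del Pezzo surface $X$ of Picard rank $1$ with $\qs(X)=0$ is rational.
\end{proposition}

\begin{proof}
Suppose that $X\setminus X^{\sm}$ contains a curve $D$. Then $D$ is ample, so $X^{\sm}$ is contained in the affine surface $X\setminus D$. This contradicts Lemma~\ref{lem:functions}(1). Hence $\Xb$ is normal, and by Theorem~\ref{thm:BT} it has at worst rational double points.

Proposition~\ref{prop:RR} and \eqref{eq:rank} give $0\geq K_X^2-10+\tau=\tau-\mu-1$, that is,
\[
\sum_x(\tau_x-\mu_x)\leq1 .
\]
By Theorem~\ref{thm:rdp}, $\Xb$ has at most one singular point, and $R$ has type $A_{n-1}$ with $n=p^e$ for some $e\geq0$. The torsion subgroup of $\Pic(Y)/R$ embeds in the discriminant group $R^\vee/R\simeq\ZZ/p^e$. By \eqref{eq:rank} and Lemma~\ref{lem:functions}(2), it is trivial. So $R$ is primitive and Lemma~\ref{lem:typeA} applies.
\end{proof}

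\begin{proposition}\label{prop:dP7}
If $p\geq7$, then $\PP^2_k$ is the only del Pezzo surface of Picard rank $1$.
\end{proposition}

\begin{proof}
Let $X$ be such a surface. By Theorem~\ref{thm:BT}, $\Xb$ is normal with at worst rational double points, and $\mu\leq8$ by \eqref{eq:rank}. By Theorem~\ref{thm:rdp}, either $R=0$, or $p=7$ and $R$ has type $A_6$. In both cases the determinant of $R$ is square-free, so $R$ is primitive. Lemma~\ref{lem:typeA} excludes $A_6$ and gives $X\simeq\PP^2_k$.
\end{proof}

\subsection{Conic bundles}
Let $\pi\colon X\to\PP^1_k$ be a Mori conic bundle. Its generic fibre $X_\eta$ is a regular conic over $k(t)$. If $X_\eta$ has a rational point, then $X_\eta\simeq\PP^1_{k(t)}$ and $X$ is rational.

\begin{lemma}\label{lem:conicodd}
If $p$ is odd, then $X$ is rational.
\end{lemma}

\begin{proof}
By Tsen's theorem, $X_\eta$ has a point over $\kb(t)$, hence over an extension of $k(t)$ whose degree is a power of $p$. By Springer's theorem on extensions of odd degree, it has a point over $k(t)$.
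\end{proof}

\begin{proposition}\label{prop:conic2}
If $p=2$ and $X$ is not rational, then $\qs(X)\neq0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BT}(1) and base change, $\mathcal V=\pi_*\omega_X^{-1}$ is locally free of rank $3$, and $X$ embeds in $P=\PP(\mathcal V)$ as a divisor of degree $2$ on the fibres. Splitting $\mathcal V$ into line bundles, we can write its equation as
\[
Q=\sum_{0\leq i\leq j\leq2}q_{ij}(t_0,t_1)\,x_ix_j,\qquad \deg q_{ij}=\frac{d_i+d_j}{2},
\]
where the integers $d_0\geq d_1\geq d_2$ have the same parity. Since $X_\eta$ has no rational point, each $q_{ii}$ is non-zero, so $d_i\geq0$. Put $d=d_0+d_1+d_2$. Note also that no non-zero linear form in the $x_i$ vanishes on $X_\eta$.

\smallskip
\emph{Step 1: $d\geq4$.} Otherwise $(d_0,d_1,d_2)$ is one of the following.
\begin{itemize}
\item $(0,0,0)$. Then $X$ is the product of $\PP^1_k$ and a geometrically integral conic.
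\item $(1,1,1)$. Then $Q$ is linear in $(t_0,t_1)$, and the projection of $X\subset\PP^1_k\times\PP^2_k$ to $\PP^2_k$ is birational.
\item $(2,0,0)$. In the chart $t_1=x_0=1$, the polynomial $Q$ has total degree $2$ in $t_0,x_1,x_2$. So $X$ is birational to a quadric surface.
\end{itemize}
In each case $X$ is rational, by Lemma~\ref{lem:sepclosed}(1). This proves Step 1.

\smallskip
\emph{Step 2: the case $q_{01}=q_{02}=q_{12}=0$.} Let $L=\OO_P(X)|_X$. The differential $dQ$ is a section of $L\otimes\Omega^1_{P/k}|_X$, and it vanishes exactly at the non-smooth points of $X$. All the derivatives $\partial Q/\partial x_i$ are zero. So $dQ$ is a section $s$ of the subbundle
\[
M=L\otimes\pi^*\Omega^1_{\PP^1}=L\otimes\pi^*\OO(-2),
\]
and $s$ has no zero on $X^{\sm}$.

For every binary form $h$ of degree $d_i-2$, the product $hx_i^2$ is a section of $M$. If $d_0\geq3$, take $s_1=t_0^{d_0-2}x_0^2$ and $s_2=t_1^{d_0-2}x_0^2$. Otherwise Step 1 gives $d_0=d_1=2$, and we take $s_1=x_0^2$ and $s_2=x_1^2$. In both cases $s_1/s_2\notin k$; in the second case this is because $x_0/x_1\notin k$ and $k$ is algebraically closed in $k(X)$. Hence one of $s_1/s$ and $s_2/s$ is a non-constant regular function on $X^{\sm}$. By Lemma~\ref{lem:functions}, $\qs(X)\neq0$.

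\smallskip
From now on, $q_{01},q_{02},q_{12}$ are not all zero. Let $g\in k[t_0,t_1]$ be their greatest common divisor.

\smallskip
\emph{Step 3: $\deg g\geq2$.} Write $(q_{12},q_{02},q_{01})=g\nu$. The entries of $\nu$ have no common zero, so $\nu$ defines a section of $P\to\PP^1_k$. Since $p=2$, all the derivatives $\partial Q/\partial x_i$ vanish along this section. The binary form $Q(\nu)$ has degree $d-2\deg g$, and it is non-zero because $X_\eta$ has no rational point.

Let $b\in\PP^1_k$ be a zero of $Q(\nu)$. Then $\nu(b)$ is a singular point of the fibre $X_b$. This fibre is irreducible, and $k(b)$ is separably closed, so it is geometrically irreducible. It is therefore geometrically a double line. In characteristic $2$ the square of a linear form has no mixed terms, so $g(b)=0$.

Suppose that $\deg g\leq1$. Then $\deg Q(\nu)\geq2$ by Step 1. By the previous paragraph, $g$ is linear, and $Q(\nu)$ vanishes to order at least $2$ at the $k$-rational zero $b$ of $g$. At the point $\nu(b)\in X(k)$, the differential $dQ$ vanishes on the tangent space of the fibre of $P$, and also on the tangent line of the section $\nu$. These span the tangent space of $P$. So $X$ is not regular at $\nu(b)$, a contradiction.

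\smallskip
\emph{Step 4: construction of a $1$-form.} Choose a non-zero binary form $h$ of degree $\deg g-2$, and put
\[
\alpha=\pi^*\Bigl(\frac hg\,(t_1\,dt_0-t_0\,dt_1)\Bigr).
\]
On a standard affine chart of $P$, with base coordinate $t$ and fibre coordinates $u,v$, the form $\alpha$ is a polynomial in $t$ times $dt/g$. The sheaf $\Omega^1_{X/k}$ is generated by $dt,du,dv$, subject to the single relation
\[
Q_t\,dt+Q_u\,du+Q_v\,dv=0 .
\]
The polynomials $Q_u$ and $Q_v$ have degree at most $1$ in $u,v$, and they are not both zero. So they do not both vanish on $X_\eta$, and $\alpha\neq0$.

It remains to check that $\alpha$ is regular at a smooth point of $X$ lying over a zero of $g$. Both $Q_u$ and $Q_v$ are divisible by $g$. Hence $Q_t$ is a unit at such a point, and
\[
\frac{dt}{g}=-\frac1{Q_t}\Bigl(\frac{Q_u}{g}\,du+\frac{Q_v}{g}\,dv\Bigr)
\]
is regular there. Thus $\alpha$ is a non-zero element of $H^0(X^{\sm},\Omega^1_{X/k})$.
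\end{proof}

\section{The rationality criterion}\label{sec:criterion}

\subsection{Statement and proof}
The reduction to Mori fibre spaces is Castelnuovo's classical argument; compare \cite{FS25}.

\begin{lemma}\label{lem:reduction}
Let $X$ be a regular projective surface over a separably closed field, with $h^1(X,\OO_X)=P_2(X)=0$. Then $X$ is birational to a del Pezzo surface of Picard rank $1$ or to a Mori conic bundle over $\PP^1_k$.
\end{lemma}

\begin{proof}
We may assume that $X$ has one of the three types in Theorem~\ref{thm:mmp}. Since $P_2(X)=0$, we have $h^2(X,\OO_X)=h^0(X,K_X)=0$, so $\chi(\OO_X)=1$. If $K_X$ is nef, then Riemann--Roch gives
\[
h^0(X,-K_X)=h^0(X,-K_X)+h^0(X,2K_X)\geq1+K_X^2\geq1 .
\]
So $-K_X$ is effective. Intersecting with an ample divisor, we find $K_X\sim0$, which contradicts $P_2(X)=0$.

If $X\to B$ is a Mori conic bundle, then $B$ is geometrically integral, and $H^1(B,\OO_B)$ injects into $H^1(X,\OO_X)=0$. So $B$ is a smooth conic, and $B\simeq\PP^1_k$.
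\end{proof}

\begin{theorem}\label{thm:castelnuovo}
Let $X$ be a regular projective surface over an arbitrary field $k$. Then $X$ becomes rational over a finite separable extension of $k$ if and only if $\qs(X)=P_2(X)=0$.
\end{theorem}

\begin{proof}
Regularity is preserved by separable extensions, and a birational map over the separable closure is defined over a finite subextension. So we may assume that $k$ is separably closed. In characteristic $0$ the statement is Castelnuovo's theorem, so let $p>0$.

If $X$ is rational, the two numbers vanish by Corollary~\ref{cor:vanishing}. Conversely, suppose that they vanish. Then $H^2(X,\OO_X)=0$, and $H^1(X,\OO_X)=0$ by Proposition~\ref{prop:irregularity}. By Lemma~\ref{lem:reduction} and the birational invariance of $\qs$, we may assume that $X$ is a del Pezzo surface of Picard rank $1$ or a Mori conic bundle over $\PP^1_k$. In the first case $X$ is rational by Proposition~\ref{prop:dP}. In the second case it is rational by Lemma~\ref{lem:conicodd} and Proposition~\ref{prop:conic2}.
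\end{proof}

\subsection{The numerical form of the criterion}
A single equation shows that $h^1(X,\OO_X)$ cannot replace $\qs(X)$ in small characteristic.

\begin{example}\label{ex:E8}
Let $k$ be an imperfect field of characteristic $p\in\{2,3,5\}$, and let $t\in k\setminus k^p$. Consider
\[
X=(y^2+x^3+z^5w+tw^6=0)\subset\PP_k(1,1,2,3),
\]
where $w,z,x,y$ have weights $1,1,2,3$. This surface avoids the singular points of the ambient space. It is smooth along $w=0$: if $z\neq0$, the derivative with respect to $w$ is non-zero, and if $z=0$, then $xy\neq0$ and one of $2y$, $3x^2$ is non-zero. It is regular on the chart $w=1$, because a derivation of $k$ sending $t$ to $1$ sends the equation to $1$.

On this chart, one of the variables $x,y,z$ appears with exponent $p$. Over $\kb$, translating it by $t^{1/p}$ turns the equation into $y^2+x^3+z^5=0$. So $\Xb$ has a single singular point, of type $E_8^0$, with Tjurina number $16$, $12$ or $10$ for $p=2$, $3$ or $5$. Thus $X$ is a geometrically normal del Pezzo surface of degree $1$, and $h^1(X,\OO_X)=P_2(X)=0$. On the other hand, Proposition~\ref{prop:RR} gives $2\qs(X)\geq\tau-9>0$. So $X$ is not separably unirational over any separable extension of $k$, although $\Xb$ is rational.
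\end{example}

\begin{theorem}\label{thm:numerical}
Let $k$ be a separably closed field of characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item a regular projective $k$-surface $X$ is rational if and only if $h^1(X,\OO_X)=P_2(X)=0$;
\item $k$ is perfect or $p\geq7$.
\end{enumerate}
\end{theorem}

\begin{proof}
The two numbers vanish on rational surfaces, by Corollary~\ref{cor:vanishing} and Proposition~\ref{prop:irregularity}. If $k$ is perfect, the converse is Zariski's theorem \cite{Zar58}. If $p\geq7$, it follows from Lemma~\ref{lem:reduction}, Proposition~\ref{prop:dP7} and Lemma~\ref{lem:conicodd}. If $k$ is imperfect and $p\leq5$, it fails by Example~\ref{ex:E8}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The problems of L\"uroth and Zariski}

\begin{theorem}\label{thm:luroth}
Let $X$ be a regular projective surface over a separably closed field $k$. The following are equivalent:
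\begin{enumerate}
\item $X$ is rational;
\item $X$ is stably rational;
\item $X$ is retract rational;
\item $X$ is separably unirational;
\item there is a morphism $\gamma\colon\PP^1_{\kb}\to\Xb^{\sm}$ with $\gamma^*T_{\Xb}$ ample;
\item $\Xb$ is rational, and $X$ is birational to a smooth projective $k$-surface.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) and (1)$\Rightarrow$(6) are standard.

For (3)$\Rightarrow$(4), let $U\to V\to U$ be a factorisation of the identity, with $U\subset X^{\sm}$ and $V\subset\PP^n_k$ dense open subsets. The differential of $V\to U$ is surjective along the image of $U$. So this map is smooth on a non-empty open set, hence dominant and separable.

The implication (4)$\Rightarrow$(1) follows from Corollary~\ref{cor:vanishing} and Theorem~\ref{thm:castelnuovo}. The implication (6)$\Rightarrow$(1), which is Coombes' theorem, follows from Theorem~\ref{thm:castelnuovo} applied to the smooth model.

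For (1)$\Rightarrow$(5), let $\varphi\colon\PP^2_k\dashrightarrow X$ be birational. Choose a $k$-line $\ell$ that avoids the finitely many base points of $\varphi$ and meets the open set where $\varphi$ is an isomorphism. By Lemma~\ref{lem:smoothlocus}, $\varphi(\ell)\subset X^{\sm}$. The bundle $\varphi^*T_X|_\ell$ contains the ample bundle $T_{\PP^2}|_\ell$ as a subsheaf of full rank, so it is ample.

Finally, assume (5). The deformations of $\gamma$ along which the tangent bundle remains ample cover a dense subset of $\Xb^{\sm}$ \cite[II.3]{Kol96b}. For $m\geq1$, every section of $(\Omega^1_{\Xb})^{\otimes m}$ over $\Xb^{\sm}$ vanishes along these curves, and hence is zero. So $\qs(X)=P_2(X)=0$, and $X$ is rational by Theorem~\ref{thm:castelnuovo}.
\end{proof}

Conditions (1)--(4) are birational, and every surface has a regular projective model. This proves the first part of Theorem C. For the second part, note that a subfield $L$ of $k(x_1,\dots,x_n)$ containing $k$ is finitely generated over $k$, and that $L\otimes_k\kb$ is a domain. So, if $L$ has transcendence degree $2$, it is the function field of a surface.

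\begin{corollary}
A separably unirational surface over an arbitrary field becomes rational over a finite Galois extension. In particular, it acquires a smooth projective model over that extension.\qed
\end{corollary}

\subsection{Quotients by subgroups of Cremona groups}

\begin{corollary}\label{cor:cremona}
Let $k$ be separably closed, and let $G\subset\Bir(\PP^n_k)$ be a subgroup whose field of invariants has transcendence degree $2$ over $k$. Then this field is purely transcendental over $k$. In particular, $k(x,y)^G$ is purely transcendental for every finite subgroup $G\subset\Bir(\PP^2_k)$, whether or not $p$ divides its order.
\end{corollary}

\begin{proof}
A field is separable over the field of invariants of any group of its automorphisms \cite[Chapter~V, \S15]{Bou}. So Theorem C applies.
\end{proof}

\subsection{Threefold fibrations}

\begin{corollary}\label{cor:fibrations}
Let $f\colon\mathcal X\to B$ be a projective morphism from a terminal threefold onto a smooth curve, over an algebraically closed field of characteristic $p>0$, with $f_*\OO_{\mathcal X}=\OO_B$. Let $X$ be the generic fibre. The following are equivalent:
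\begin{enumerate}
\item for some finite separable cover $B'\to B$, the threefold $\mathcal X\times_BB'$ is birational over $B'$ to $\PP^2\times B'$;
\item $\qs(X)=P_2(X)=0$;
\item the smooth locus of the geometric generic fibre contains a very free rational curve.
\end{enumerate}
If $p\geq7$, they are also equivalent to $h^1(X,\OO_X)=P_2(X)=0$, and they hold for every del Pezzo fibration.
\end{corollary}

\begin{proof}
The surface $X$ is regular, because terminal varieties are regular in codimension $2$ \cite[Theorem~2.29]{Kol13}. It is geometrically integral because $B$ is a curve \cite[Lemma~7.2]{Bad01}. Apply Theorems~\ref{thm:castelnuovo}, \ref{thm:luroth} and~\ref{thm:numerical} over the separable closure of the function field of $B$. For a del Pezzo fibration with $p\geq7$, Theorem~\ref{thm:BT} gives $h^1(X,\OO_X)=0$.
\end{proof}

By Example~\ref{ex:E8}, for $p\leq5$ the map $\mathbb{A}^3\to\mathbb{A}^1$ given by $y^2+x^3+z^5$ has rational geometric fibres, but no separable base change makes it birationally trivial.

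\subsection{A del Pezzo surface that is not unirational}
A smooth del Pezzo surface of degree $2$ with a dense set of rational points is unirational \cite{STV14}. We show that this fails for regular ones. The proof differentiates a rational curve with respect to the coefficients of the equation, in the spirit of the variational method of Clemens and Ein \cite{Cle86,Ein88}.

\begin{theorem}\label{thm:nonunirational}
Let $k$ be a separably closed field of characteristic $2$ with $[k:k^2]\geq2^{15}$. Let $f=\sum_{|I|=4}t_Ix^I$ be a quartic form in $x_0,x_1,x_2$ whose fifteen coefficients are distinct members of a $2$-basis of $k$. Then
\[
X=(w^2=f)\subset\PP_k(1,1,1,2)
\]
is a geometrically normal del Pezzo surface of degree $2$. It is geometrically rational and $X(k)$ is dense, but $X$ is not unirational.
\end{theorem}

\begin{proof}
Choose derivations $D_I$ of $k$ with $D_I(t_J)=\delta_{IJ}$. On the chart $x_i=1$, the derivation attached to the monomial $x_i^4$ sends the equation to $1$. These three charts cover $X$, so $X$ is regular.

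The non-smooth locus lies over the common zeros of the partial derivatives of $f$. For the form $x_0^3x_1+x_1^3x_2+x_2^3x_0$, the partial derivatives have no common zero on the line $x_2=0$. The same holds for $f$, because the $t_I$ are algebraically independent over $\mathbb{F}_2$. Hence the non-smooth locus is finite, and $\Xb$ is normal and integral. By adjunction, $X$ is a del Pezzo surface of degree $2$. It is geometrically rational by Theorem~\ref{thm:BT}, and $X(k)$ is dense by Lemma~\ref{lem:sepclosed}.

Suppose that there is a dominant map $\PP^n_k\dashrightarrow X$. Choose three $k$-points in its domain whose images in $\PP^2_k$ are not collinear, and a parametrised rational curve through them. We obtain binary forms $\gamma_0,\gamma_1,\gamma_2$ over $k$, of some degree $e\geq1$, which are linearly independent and have no common zero, and a form $W$ of degree $2e$ with $W^2=f(\gamma)$. Applying $D_I$ to the coefficients of this identity gives
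\begin{equation}\label{eq:derivative}
\sum_{j=0}^2\frac{\partial f}{\partial x_j}(\gamma)\,D_I\gamma_j=\gamma^I .
\end{equation}

Let $\mathcal E=\gamma^*T_{\PP^2}=\OO(e)^{\oplus3}/\OO$. This bundle on $\PP^1_k$ is globally generated, of rank $2$ and degree $3e$. Since $\sum_j x_j\,\partial f/\partial x_j=4f=0$, the partial derivatives of $f$ define a map $\delta\colon\mathcal E\to\OO(4e)$. Let $\xi_I\in H^0(\mathcal E)$ be the class of $D_I\gamma$. By \eqref{eq:derivative}, $\delta(\xi_I)=\gamma^I$. The forms $\gamma^I$ have no common zero, so $\delta$ is surjective and $\ker\delta\simeq\OO(-e)$.

Fix a multi-index $J$ with $|J|=3$, and let $\epsilon_0,\epsilon_1,\epsilon_2$ be the standard basis of $\ZZ^3$. The sections
\[
c_{ij}=\gamma_i\,\xi_{J+\epsilon_j}+\gamma_j\,\xi_{J+\epsilon_i}
\]
of $\mathcal E(e)$ are killed by $\delta$, so they belong to $H^0((\ker\delta)(e))\simeq k$. They satisfy $\gamma_0c_{12}+\gamma_1c_{02}+\gamma_2c_{01}=0$. As the $\gamma_i$ are linearly independent, all the $c_{ij}$ vanish.

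Since this holds for every $J$, the rational section $\xi_I/\gamma^I$ of $\mathcal E(-4e)$ does not depend on $I$. It is therefore regular everywhere, and it splits $\delta$. Thus $\mathcal E\simeq\OO(4e)\oplus\OO(-e)$, which is not globally generated. This contradiction shows that $X$ is not unirational.
\end{proof}

\end{document}
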